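\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ii{\mathrm{i}}
\newcommand\ee{\mathrm{e}}
\newcommand\ud{\,\mathrm{d}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cD{\mathcal{D}}
\newcommand\cY{\mathcal{Y}}
\newcommand\bU{\mathbf{U}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\bh{\mathbf{h}}
\newcommand\bF{\mathbf{F}}
\newcommand\sh{\mathsf{h}}
\newcommand\sa{\mathsf{a}}
\newcommand\av[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator\sech{sech}

\title[Cubic-quintic solitons at all but countably many frequencies]
{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation at all but countably many frequencies}
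\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The focusing-defocusing cubic-quintic Schr\"odinger equation on the line has solitary waves of every frequency $\omega\in(0,\frac3{16})$. Martel proved their asymptotic stability in the energy space for $\omega\le\frac18$. We prove it for every $\omega\le\frac9{49}$, and for all the other frequencies outside a closed countable set. Near $\frac3{16}$, the linearized problem turns out to have arbitrarily many internal modes, and we verify the Fermi golden rule at every order that they require.
\end{abstract}
\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{NLS}
\ii\partial_t\psi+\partial_x^2\psi+f(\psi)=0,\qquad f(\psi)=|\psi|^2\psi-|\psi|^4\psi,\qquad (t,x)\in\R\times\R .
\end{equation}
Each initial datum in $H^1(\R)$ gives a unique global solution \cite{Ca}. Its energy is constant in time, and so are its mass and momentum
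\[
\cM(\psi)=\int|\psi|^2,\qquad \cP(\psi)=\operatorname{Im}\int\bar\psi\,\partial_x\psi .
\]
Translations, phase rotations and Galilean boosts map solutions to solutions. Standing waves $\ee^{\ii\omega t}\phi_\omega(x)$ exist for $0<\omega<\frac3{16}$, with
\[
\phi_\omega(x)^2=\frac{4\omega}{1+\sqrt{1-\frac{16}3\omega}\,\cosh(2\sqrt\omega x)} .
\]
As $\omega\uparrow\frac3{16}$, the profile develops a plateau whose length tends to infinity. We call this the flat-top limit. All these waves are orbitally stable.

\begin{proposition}[Ohta {\cite[Theorem 3]{Oh}}]\label{P:orb}
Given $\omega_0\in(0,\frac3{16})$ and $\varepsilon>0$, every solution of \eqref{NLS} with $\|\psi(0)-\phi_{\omega_0}\|_{H^1}$ small enough satisfies
\[
\sup_t\inf_{\gamma,\sigma}\|\psi(t,\cdot+\sigma)-\ee^{\ii\gamma}\phi_{\omega_0}\|_{H^1}<\varepsilon .
\]
\end{proposition}

Martel \cite{M1} proved asymptotic stability in $H^1(\R)$ for $\omega_0\in(0,\frac18]$ and left the remaining frequencies open. Our main result reaches the same conclusion on the whole branch, up to a countable set.

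\begin{theorem}\label{T:1}
There is a countable set $\Omega_*\subset(\frac9{49},\frac3{16})$, closed in $(0,\frac3{16})$, such that the following holds for every $\omega_0\in(0,\frac3{16})\setminus\Omega_*$ and some $\delta=\delta(\omega_0)>0$. If $\psi$ solves \eqref{NLS} and $\|\psi(0)-\phi_{\omega_0}\|_{H^1}<\delta$, then there are $\beta_+\in\R$, $\omega_+\in(0,\frac3{16})$ and real functions $\gamma(t)$, $\sigma(t)$ such that, for every bounded interval $I$,
\[
\lim_{t\to+\infty}\ \sup_{x\in I}\big|\ee^{-\ii\gamma(t)}\psi(t,x+\sigma(t))-\ee^{\ii\beta_+x}\phi_{\omega_+}(x)\big|=0 .
\]
\end{theorem}

The difficulty at large frequencies is spectral. Internal modes and resonances are defined in \S\ref{s:spec}.

\begin{theorem}\label{T:2}
There is a nondecreasing sequence $\omega_j\in[\frac9{49},\frac3{16})$, $j\ge1$, tending to $\frac3{16}$, such that $\phi_\omega$ has exactly $\#\{j:\omega_j<\omega\}$ internal modes. The $j$-th one has frequency $\omega\nu_j$, where $\nu_j\in(0,1)$ is analytic and strictly decreasing on $(\omega_j,\frac3{16})$ and tends to $0$ as $\omega\uparrow\frac3{16}$. The values of $\omega$ with a resonance form a discrete subset of $(\frac9{49},\frac3{16})$.
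\end{theorem}

\begin{remark}
Theorem \ref{T:1} involves no spectral hypothesis and no symmetry of the perturbation, and its proof uses no numerical computation. There is no exception up to $\frac9{49}\approx0.1837$, to be compared with $\frac3{16}=0.1875$. We do not know whether $\Omega_*$ is empty.
\end{remark}

\begin{remark}
It is reported in \cite{M1,CG}, following \cite{PKA}, that \eqref{NLS} has no internal mode. By Theorem \ref{T:2}, this is true for $\omega\le\frac9{49}$ but false near $\frac3{16}$. The theorems of \cite{M1,CG} are not affected. The modes are sound waves trapped in the plateau. Such waves are known to physicists in related models \cite{TAMP,AAA}.
\end{remark}

To our knowledge, $(0,\frac18]$ has remained the largest range known for \eqref{NLS} in the energy space. Rialland \cite{R1} extended the method of \cite{M1} to small solitons of near-cubic equations. Collot and Germain \cite{CG} obtained decay and modified scattering for data in a weighted space, assuming that there is no internal mode and no resonance.

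An internal mode can only be damped through a nonlinear coupling to radiation, whose nonvanishing is called the Fermi golden rule \cite{Si,BP}. On the line, this rule was verified at second order, for one mode and close to the cubic equation, by Martel \cite{M2}, Rialland \cite{R2}, and Cuccagna and Maeda \cite{CM2}. Orders three and four are treated in \cite{CM3} under spectral and nonvanishing hypotheses. In Theorem \ref{T:1}, the number of modes and the order of the rule are both unbounded.

Our proof has three parts. In Section \ref{S:modes}, we combine the conjugate identity of \cite{CGNT,M1} with a mass coordinate to show that each $\nu_j$ decreases with $\omega$. Every mode can therefore be followed analytically up to the flat-top limit.

In Section \ref{S:FGR}, we compute in this limit the golden rule coefficient of order $N$ of any mode. It is a nonzero multiple of the $N$-th Taylor coefficient of $\exp(-\frac43\arctan z)$, which never vanishes. The use of analyticity to propagate the golden rule is suggested in \cite{CM2}. The cancellation of quadratic resonances that we meet is classical for gas in an open tube \cite{SM}.

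In Section \ref{S:AS}, we follow the scheme of Cuccagna and Maeda: a refined profile \cite{CM1}, the virial estimate of Kowalczyk, Martel and Mu\~noz \cite{KMM}, and a smoothing estimate for a truncation of the solution \cite{CM2}. We arrange it so that the golden rule is needed only for pure powers of each mode, which is what Section \ref{S:FGR} provides.

\subsection*{Notation}
We write $\|\cdot\|$ for the $L^2$ norm and $\langle x\rangle=(1+x^2)^{1/2}$. The spaces
\[
X_\eta=\ee^{-\eta\langle x\rangle}H^2(\R),\qquad X^0_\eta=\ee^{-\eta\langle x\rangle}L^2(\R)
\]
consist of scalar or $\mathbb C^2$-valued functions. We use the matrices $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

\section{Preliminaries}

\subsection{Solitary waves}
We parametrize the frequencies by $\ell\in(0,\infty)$:
\[
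\omega=\tfrac3{16}\tanh^2\ell,\qquad a=1/\sinh\ell,\qquad b=\coth\ell .
\]
The substitution $\psi=(3\omega)^{1/4}\ee^{\ii\omega t}U(\omega t,y)$, $y=\sqrt\omega x$, turns \eqref{NLS} into
\begin{equation}\label{scaled}
\ii\partial_tU+U''-U+g(|U|^2)U=0,\qquad g(\varrho)=4b\varrho-3\varrho^2 .
\end{equation}
The solitary wave becomes $Q=\sqrt R$, where
\begin{equation}\label{R}
R=\frac{\sinh\ell}{\cosh\ell+\cosh2y},\qquad (R')^2=4R^2(1-2bR+R^2),\qquad \partial_\ell R=R(b-R).
\end{equation}
We have $\max R=\tanh\frac\ell2<1$ and $\int R=\ell$. Hence $\cM(\phi_\omega)=\sqrt3\,\ell$ has a positive derivative in $\omega$. Moreover, $\omega\le\frac9{49}$ if and only if $\max R^2\le\frac34$.

\subsection{Spectral properties}\label{s:spec}
Let
\[
L_+=-\partial_y^2+1-12bR+15R^2,\qquad L_-=-\partial_y^2+1-4bR+3R^2 .
\]
By \cite{We}, $L_-\ge0$, and the kernels of $L_-$ and $L_+$ are spanned by $Q$ and $Q'$. The linearization of \eqref{scaled}, written for $(U,\bar U)$, is $\ii\partial_t\bU=\cH\bU$ with
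\[
\cH=\frac12\begin{pmatrix}L_++L_-&L_+-L_-\\L_--L_+&-L_+-L_-\end{pmatrix}.
\]
The operator $\sigma_3\cH$ is symmetric, and $\sigma_1\cH=-\cH\sigma_1$. An \emph{internal mode} is an eigenvalue of $\cH$ in $(0,1)$. A \emph{resonance} is a nonzero bounded solution of $\cH\bU=\bU$. Only real eigenvalues will matter.

For real $\nu$, the operator $\cH-\nu:X_\eta\to X_\eta^0$ is Fredholm if neither $\sqrt{1-\nu}$ nor $\sqrt{1+\nu}$ has real part $\pm\eta$. Its index is zero if $\eta^2<1-|\nu|$.

\subsection{Conjugate identity}
Let
\[
S=Q\,\partial_y\,Q^{-1},\qquad M_+=-\partial_y^2+1-R^2,\qquad M_-=-\partial_y^2+1+3R^2 .
\]
After scaling, \cite[Lemma 2]{M1} states that $S^2L_+L_-=M_+M_-S^2$ for all $\ell>0$.

Fix $\nu>0$. With $u_1=U+V$ and $u_2=U-V$, the equation $\cH(U,V)=\nu(U,V)$ reads $L_+u_1=\nu u_2$, $L_-u_2=\nu u_1$. Then $v_1=S^2u_2$ and $v_2=\nu^{-1}M_-v_1$ solve
\begin{equation}\label{v}
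M_-v_1=\nu v_2,\qquad M_+v_2=\nu v_1 .
\end{equation}
This map is injective, because $\ker S^2=\operatorname{span}(Q,yQ)\subset\ker L_+L_-$. By the adjoint identity, $u_1=(S^*)^2v_2$ and $u_2=\nu^{-1}L_+u_1$ define a map in the other direction. It is injective on bounded solutions, since $(S^*)^2=Q^{-1}\partial_y^2Q$. Both maps are differential operators with bounded coefficients. Thus the two systems have the same number of independent solutions in $L^\infty$, in $L^2$ and in $X_1$.

\begin{lemma}\label{L:1}
For every $\nu>0$, $\cH-\nu$ is injective on $X_1$. There is no eigenvalue in $[1,\infty)$. The internal modes are finite in number, algebraically simple, and satisfy $\nu^2\ge1-\max R^2$. Their eigenfunctions can be chosen real and even or odd, and then $\int\sigma_3\bU\cdot\bU>0$.
\end{lemma}

The absence of embedded eigenvalues is known more generally \cite{CGP}; see also \cite{Kim}, which uses fluid variables.

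\begin{proof}
As $y\to+\infty$, \eqref{v} has a basis of solutions asymptotic to $(1,1)\ee^{\pm\sqrt{1-\nu}\,y}$ and $(1,-1)\ee^{\pm\sqrt{1+\nu}\,y}$. If $\nu=1$, the first pair is replaced by $(1,1)$ and $(y,y)$. Write the solution with the fastest decay as $(f_1,-f_2)$. The $f_i$ are positive and decreasing near $+\infty$, and
\[
f_1''=(1+3R^2)f_1+\nu f_2,\qquad f_2''=(1-R^2)f_2+\nu f_1 .
\]
All the coefficients are positive. So the $f_i$ are positive, decreasing and convex on $\R$, hence unbounded. A solution in $X_1$, or in $L^2$ when $\nu\ge1$, is a multiple of this one and must vanish. For $\nu<1$, a two-dimensional space of $L^2$ solutions would contain it. So eigenspaces are one-dimensional, which gives reality and parity.

Next, $\int\sigma_3\bU\cdot\bU=\int u_1u_2=\nu^{-1}\int u_2L_-u_2>0$, which excludes a Jordan block. The lower bound on $\nu^2$ follows from $M_-\ge1$ and $M_+\ge1-\max R^2$.

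Finally, solutions $v,\tilde v\in L^2$ of \eqref{v} with distinct $\nu$ satisfy $\int v_1\tilde v_2=0$. Hence the form $\int(v_1M_-v_1+v_2M_+v_2-2v_1v_2)$ is negative definite on the span of all eigenfunctions. It dominates $\int(|v'|^2-R^2|v|^2)$, which has finite Morse index.
\end{proof}

\subsection{Mass coordinate}
Let $s=2\int_0^yR\in(-\ell,\ell)$. By \eqref{R}, $R$ becomes
\[
r(s)=b-a\cosh s .
\]
Since $\partial_y=2r\partial_s$ and $r_s^2-2rr_{ss}=1-r^2$, we have
\[
M_+(r^{-1/2}h)=-4r^{3/2}h_{ss},\qquad M_-(r^{-1/2}h)=4r^{3/2}(h-h_{ss}).
\]
With $v=r^{-1/2}(w,q)$, the system \eqref{v} therefore becomes
\begin{equation}\label{wq}
w-w_{ss}=\lambda r^{-2}q,\qquad -q_{ss}=\lambda r^{-2}w,\qquad \lambda=\nu/4 .
\end{equation}
For an internal mode, $v$ and $v'$ are $O(\ee^{-\kappa|y|})$ with $\kappa=\sqrt{1-\nu}$, so
\begin{equation}\label{edge}
|w|+|q|+r|w_s|+r|q_s|\le Cr^{(1+\kappa)/2}.
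\end{equation}
Let $d=\ell-|s|$. Uniformly for $\ell\ge1$, $r$ is comparable to $\min(d,1)$, and $|r-1|\le C\ee^{-d}$.

\section{Internal modes}\label{S:modes}

\subsection{Frequencies with no internal mode}

\begin{lemma}\label{L:2}
If $\omega\le\frac9{49}$, there is no internal mode and no resonance.
\end{lemma}

\begin{proof}
Let $v\ne0$ be a real bounded solution of \eqref{v} with $0<\nu\le1$. Then $v'$ decays exponentially. Set $W=R^2\le\frac34$ and $e=1-2bR+R^2\ge0$. We have
\[
\int\big(|v'|^2+\mathsf Av\cdot v\big)=0,\qquad \mathsf A=\begin{pmatrix}1+3W&-\nu\\-\nu&1-W\end{pmatrix}.
\]
The lowest eigenvalue of $\mathsf A$ is at least
\[
1+W-\sqrt{1+4W^2}=\frac{W(2-3W)}{1+W+\sqrt{1+4W^2}}\ge\tfrac3{10}W(2-3W),
\]
because the denominator is increasing and equals $\frac{10}3$ at $W=\frac23$. For $\chi=\frac15R^3R'$, \eqref{R} gives
\[
\chi'+\chi^2=\tfrac45W^2\big(\tfrac92e-\tfrac12(1-W)+\tfrac15eW^2\big)\le\tfrac45W\big(5eW-\tfrac12W(1-W)\big).
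\]
Let $R_0=\frac{\sqrt3}2$. Since $2b=\max R+1/\max R\ge R_0+R_0^{-1}$, we have $e\le(R_0-R)(R_0^{-1}-R)$. Also $R(R_0^{-1}-R)\le\frac13$. Thus, for $y\ne0$,
\[
5eW\le\tfrac53R(R_0-R)<(\tfrac34-W)(1+\tfrac12W)=\tfrac38(2-3W)+\tfrac12W(1-W).
\]
So $\chi'+\chi^2<\frac3{10}W(2-3W)$, and
\[
0>\int\big(|v'|^2+(\chi'+\chi^2)|v|^2\big)=\int|v'-\chi v|^2,
\]
which is absurd.
\end{proof}

\subsection{Monotonicity}
Being simple, an internal mode and its eigenfunction depend analytically on $\ell$, locally.

\begin{lemma}\label{L:3}
Every internal mode satisfies $\partial_\ell\nu<0$.
\end{lemma}

\begin{proof}
We differentiate \eqref{v} in $\ell$, test against $v$ and use \eqref{R}:
\begin{equation}\label{HF}
2\,\partial_\ell\nu\int v_1v_2\ud y=\int2R^2(b-R)(3v_1^2-v_2^2)\ud y=\int a\cosh s\,(3w^2-q^2)\ud s .
\end{equation}
Here $\int v_1v_2=\nu^{-1}\int v_1M_-v_1>0$. In the rest of the proof, primes and integrals refer to $s$. Set
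\[
T=\sech^2\tfrac s2,\quad T_0=\sech^2\tfrac\ell2,\quad t=T_0/T,\quad\tau=\tfrac12\tanh\tfrac s2,\quad c=\tfrac12\coth\tfrac\ell2 .
\]
Then $a=cT_0$, $r=2c(1-t)$ and $T''=T-\frac32T^2$. By Lemma \ref{L:2}, $T_0=1-\max R^2<\frac14$.

Let $\Gamma=\lambda r^{-2}wq$ and $\xi=2r\tau=4c\tau-a\sinh s$. We multiply \eqref{wq} by $\eta_1w$, by $\eta_2q$, and by $2\xi(w',q')$, with $\eta_1,\eta_2$ smooth. The boundary terms vanish by \eqref{edge}, and we get
\begin{gather*}
\int\eta_1\Gamma=\int\eta_1(w'^2+w^2)-\tfrac12\eta_1''w^2,\qquad
\int\eta_2\Gamma=\int\eta_2q'^2-\tfrac12\eta_2''q^2,\\
\int(cT-a\cosh s)(w'^2+q'^2-w^2)+(2cT+2a\cosh s-4a)\Gamma=0 .
\end{gather*}
Take $\eta_1=2cT+a\cosh s-3a$ and $\eta_2=a\cosh s-a$, and eliminate $\Gamma$. The right side of \eqref{HF} becomes $-2c\,\mathcal Q$, where
\begin{align*}
\mathcal Q&=\int(T-T_0)(3w'^2+q'^2)+(\tfrac32T^2-3T_0)w^2\\
&=\int(T-T_0)\big(3(w'-\tau w)^2+q'^2\big)+\tfrac34(T-3T_0)w^2 .
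\end{align*}
The last integrand is even, and it is positive where $t<\frac13$ and $w\neq0$. It remains to see that it is nonnegative where $s>0$ and $t\ge\frac13$.

In that region $r^2=(1-t)^2/(1-T_0)<\frac23$. Hence $\det\mathsf A\ge1-\nu^2>0$, and $|v|^2$ is a convex function of $y$. It tends to $0$, so it is nonincreasing. This means that
\[
ww'+qq'\le-\varsigma(w^2+q^2),\qquad\varsigma=-\frac{r'}{2r}=\frac{\tau t}{1-t}.
\]
Expanding $3(w'-\tau w+\frac23\varsigma w)^2+(q'+2\varsigma q)^2\ge0$, we deduce
\[
3(w'-\tau w)^2+q'^2\ge(\tfrac83\varsigma^2+4\varsigma\tau)w^2 .
\]
Since $4\tau^2t=t-T_0>t-\frac14$, the integrand is at least $Tw^2$ times
\[
(t-\tfrac14)\frac{3-t}{3(1-t)}-\tfrac34(3t-1)=\frac{\frac{23}4(t-\frac12)^2+\frac1{16}}{3(1-t)}>0 .\qedhere
\]
\end{proof}

\subsection{The flat-top limit}
We order the internal modes as $\nu_1<\nu_2<\cdots$, and set $\lambda_j=\nu_j/4$ and $\epsilon=\pi/(2\ell)$.

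\begin{lemma}\label{L:4}
For each $j\ge1$, the mode $\nu_j$ exists for large $\ell$, and
\begin{equation}\label{lam}
\lambda_j^2=j^2\epsilon^2\big(1+j^2\epsilon^2+O(\epsilon^3)\big).
\end{equation}
For each $J\geq1$ and $m\in\Z^J\setminus\{0\}$, we have $\sum m_j\nu_j\ne0$ for large $\ell$.
\end{lemma}

\begin{proof}
Write $\lambda^2=k^2+k^4$ and $H=\lambda q+k^2w$. By parity we work on $0<d<\ell$, where \eqref{wq} reads
\[
H''+k^2H=-k^2(r^{-2}-1)(H+w),\qquad w-w''=r^{-2}(H-k^2w).
\]
Let $\mathcal G^\pm$ be the inverse of $1-\partial_d^2$ with the Dirichlet condition at $0$, and the Neumann ($+$) or Dirichlet ($-$) condition at $\ell$. Let $\mathcal K$ be the operator with kernel $k^{-1}\sin(k\min(d,d'))\cos(k\max(d,d'))$. Consider the system
\begin{equation}\label{fix}
H=k^{-1}\sin kd+k^2\mathcal K\big[(r^{-2}-1)(H+w)\big],\qquad w=\mathcal G^\pm\big[r^{-2}(H-k^2w)\big]
\end{equation}
in the spaces $B_\gamma$ with norm $\sup r^{-3/4}\ee^{-\gamma d}|\cdot|$, for $\gamma\in\{\frac14,\frac12\}$.

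The kernel of $\mathcal G^\pm$ is bounded by $C\min(d,d',1)\ee^{-|d-d'|}$. For complex $|k|\le\frac18$, that of $\mathcal K$ is bounded by $C\min(d,d')\ee^{(d+d')/8}$. So $\mathcal G^\pm r^{-2}$ and $\mathcal K(r^{-2}-1)$ are bounded on $B_\gamma$, uniformly in $\ell\geq1$. By Neumann series, there is $k_0>0$ such that \eqref{fix} has a unique solution for $|k|\le k_0$, uniformly bounded and analytic in $k^2$. Define
\[
\Theta^\pm(k)=\arctan\Big(k^2\int_0^\ell\sin(kd)(r^{-2}-1)(H+w)\Big).
\]
These functions are odd, analytic and $O(k^3)$, uniformly in $\ell$. The kernel of $\mathcal G^+-\mathcal G^-$ is $\sinh d\,\sinh d'/(\sinh\ell\cosh\ell)$. Hence $(\mathcal G^+-\mathcal G^-)r^{-2}:B_{1/4}\to B_{1/2}$ has norm $O(\ee^{-\ell/4})$, and $\Theta^+-\Theta^-=O(\ee^{-\ell/4})$.

By \eqref{edge}, an eigenfunction with $0<k<k_0$ is a multiple of a solution of \eqref{fix}. Conversely, a solution of \eqref{fix} gives an even eigenfunction if the sign is $+$ and $H'(\ell)=0$. It gives an odd one if the sign is $-$ and $H(\ell)=0$. Now $H(\ell)$ and $H'(\ell)$ are nonzero multiples of $\sin(k\ell+\Theta^\pm)$ and $\cos(k\ell+\Theta^\pm)$. For large $\ell$, the $j$-th mode is thus given by
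\[
k+\ell^{-1}\Theta^\pm(k)=j\epsilon,
\]
with the sign $+$ for odd $j$ and $-$ for even $j$. Therefore $k=j\epsilon+O(\epsilon^4)$, which proves \eqref{lam}.

Let $K_\ell$ be the inverse function of $k+\ell^{-1}\Theta^+(k)$, and let $\Lambda_\ell=K_\ell(1+K_\ell^2)^{1/2}$. Then $\lambda_j=\Lambda_\ell(j\epsilon)+O(\ee^{-\ell/4})$. The $\Lambda_\ell$ are odd and analytic in a fixed disc, where they converge uniformly to $k(1+k^2)^{1/2}$. By Vandermonde's determinant, there is a least $p\ge0$ with $\sum m_jj^{2p+1}\ne0$. Then
\[
\sum m_j\lambda_j\sim\binom{1/2}{p}\epsilon^{2p+1}\sum m_jj^{2p+1}\ne0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T:2}}
By Lemma \ref{L:3} and the lower bound in Lemma \ref{L:1}, an internal mode continues analytically to all larger $\ell$. It continues to smaller $\ell$ as long as it stays away from $1$. Branches do not cross, by simplicity. Hence $\nu_j$ is analytic and decreasing on an interval $(\ell_j,\infty)$ and does not exist elsewhere. Lemmas \ref{L:1}, \ref{L:2} and \ref{L:4} give the other claims on $\omega_j$ and $\nu_j$.

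For $\nu=1$, the solutions of \eqref{v} that are bounded at $+\infty$ have a basis given by Volterra equations, since $R^2=O(\ee^{-4|y|})$. This basis is analytic in $\ell$. Even and odd resonances are thus the zeros of two analytic determinants. By Lemma \ref{L:2}, these do not vanish for $\omega\le\frac9{49}$. \qed

\smallskip
By analyticity and Lemma \ref{L:4}, any nontrivial relation $\sum m_j\nu_j=m_0$ with integer coefficients holds only on a discrete set of $\ell$. We use this fact freely below.

\section{The Fermi golden rule}\label{S:FGR}

Fix $j\ge1$ and $N\ge2$, and write $\nu=\nu_j$, $\lambda=\nu/4$ and $D=z\partial_z$. In this section, series in $z$ are taken modulo $z^{N+1}$, and $F_n$ is the coefficient of $z^n$ in $F$. We replace $U$ and $\bar U$ in \eqref{scaled} by two series with $U_0=V_0=Q$, where $z$ stands for $\ee^{-\ii\nu t}$:
\begin{equation}\label{UV}
U''-U+\nu DU+g(UV)U=0,\qquad V''-V-\nu DV+g(UV)V=0 .
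\end{equation}
At order $n\geq1$, this reads
\begin{equation}\label{Gn}
(\cH-n\nu)(U_n,V_n)=G_n,
\end{equation}
where $G_1=0$ and $G_n$ is a polynomial in the coefficients of lower order. We take for $(U_1,V_1)$ a real eigenfunction. Its normalization amounts to rescaling $z$ and plays no role.

By Theorem \ref{T:2}, the set $\mathcal J=\{\ell>\ell_j:(N-1)\nu<1\}$ is an interval unbounded from above. Outside a discrete subset of $\mathcal J$, none of $2\nu,\dots,(N-1)\nu$ is an eigenvalue. Then \eqref{Gn} has a unique $L^2$ solution for $2\le n<N$, and $G_N$ is defined.

\begin{proposition}\label{P:FGR}
For all $\ell\in\mathcal J$ outside a countable set, the equation $(\cH-N\nu)\bU=G_N$ has no solution in $X_1$. If moreover $N\nu>1$, it has no solution in $L^2$.
\end{proposition}

\subsection{Reduction to large $\ell$}
Work near a point of $\mathcal J$, with $\eta>0$ small. By the analytic Fredholm theorem, $U_n$ and $V_n$ are meromorphic in $\ell$ with values in $X_\eta$, for $1\le n<N$. We have
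\[
(-\partial_y^2+1+n\nu)V_n=(g(UV)V)_n .
\]
Each monomial on the right contains a factor $V_k$ with $k<n$. By induction, $V_n$ is meromorphic with values in $\ee^{-|y|}L^\infty$. Each monomial of $G_N$ contains a factor $V_k$ and a factor $U_l$. So $G_N$ is meromorphic with values in $\ee^{-(1+\eta)|y|}L^\infty\subset X_1^0$.

Suppose that $N\nu>1$ and that $(U_N,V_N)$ is an $L^2$ solution. Then $U_N''+(N\nu-1)U_N$ and $V_N''-(1+N\nu)V_N$ are $O(\ee^{-(1+\eta)|y|})$, and it follows that $(U_N,V_N)\in X_1$. So the second claim follows from the first.

The operator $\cH-N\nu:X_1\to X_1^0$ is Fredholm for all $\ell\in\mathcal J$, and it is injective by Lemma \ref{L:1}. Locally in $\ell$, its range has a fixed finite-dimensional complement. The component of $G_N$ in this complement is meromorphic, and it vanishes exactly when the equation is solvable in $X_1$. Since $\mathcal J$ is connected, solvability holds either on a countable set or for all $\ell$ except the poles.

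For large $\ell$, Lemma \ref{L:4} shows that $N\nu<1$ and that none of $2\nu,\dots,N\nu$ is an eigenvalue. So \eqref{UV} has a solution with $L^2$ coefficients up to order $N$. It suffices to derive a contradiction from the assumption
\begin{equation}\label{bad}
U_N\in X_1\quad\text{for all large }\ell .
\end{equation}

\subsection{Lagrangian variables}
Let $\delta=1/(4N)$ and take $\ell$ so large that $\nu<\delta$. Let $\mathcal C$ be the algebra of series $F$ such that $F_n$ and all its derivatives are $O(\ee^{n\delta|y|})$, with constants depending on $\ell$. Since $\sqrt{1-n\nu}>1-n\delta$, induction on $n$ in \eqref{UV} gives $U/Q,\,V/Q\in\mathcal C$.

Write $U=\sqrt\varrho\,\ee^{\vartheta}$ and $V=\sqrt\varrho\,\ee^{-\vartheta}$. Then \eqref{UV} becomes
\[
\nu D\varrho+2(\varrho\vartheta_y)_y=0,\qquad
\nu D\vartheta+\vartheta_y^2+(\sqrt\varrho)_{yy}/\sqrt\varrho-1+g(\varrho)=0 .
\]
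The first equation gives $\int\varrho_n=0$ for $n\ge1$. Hence the series
\[
s(y,z)=-\ell+2\int_{-\infty}^y\varrho
\]
differs from its constant term, the mass coordinate, by an element of $R\,\mathcal C$. We invert it as a formal series, $y=Y(s,z)$ for $|s|<\ell$, and regard $\varrho$ and $\vartheta$ as series with coefficients depending on $s$.

From now on $D$ acts at fixed $s$, and primes denote $\partial_s$. We have $\partial_y=2\varrho\,\partial_s$ and $(\sqrt\varrho)_{yy}/\sqrt\varrho=\varrho'^2+2\varrho\varrho''$. The two equations give
\begin{equation}\label{Bern}
\nu DY=2\vartheta_y,\qquad \nu D\vartheta=\vartheta_y^2+1-\varrho'^2-2\varrho\varrho''-g(\varrho).
\end{equation}
Define
\[
w=\varrho-r,\qquad P=\varrho^2(\varrho-b-\varrho''),\qquad\Sigma=\varrho^{-1}-r^{-1}.
\]
These series have no constant term. Differentiating the Eulerian equation for $\vartheta$ in $y$ gives
\[
\nu D\vartheta_y=-2\varrho\big(\varrho'^2+2\varrho\varrho''+g(\varrho)\big)'=4P' .
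\]
Since $2Y'=1/\varrho$, we obtain
\begin{equation}\label{Lag}
2\lambda^2D^2Y=P',\qquad P''=\lambda^2D^2\Sigma,\qquad w-w''=\varrho^{-2}P .
\end{equation}

As functions of $y=Y_0(s)$, Taylor's formula shows that $Y-Y_0\in\mathcal C$, and then that $w,P\in R\,\mathcal C$. In particular $|w_n|+|P_n|\le C_\ell\,r^{1-n\delta}$. Also $P_1\ne0$: otherwise \eqref{Lag} and \eqref{Bern} would give $Y_1=w_1=\vartheta_1=0$, hence $U_1=V_1=0$. So we can rescale $z$, by a factor depending on $\ell$, to arrange that
\begin{equation}\label{norm}
\max_{1\le n\le N}\ \sup_s\frac{|P_n|}{\epsilon^2d\,r^{-n\delta}}=1 .
\end{equation}

\subsection{The long wave expansion}
For a series $F$, we write $F=O(h)$ if $|F_n|\le Ch\,r^{-n\delta}$ for all $n\le N$, with $C$ independent of $\ell$. This notation is compatible with products, and $P=O(\epsilon^2d)$.

\begin{lemma}\label{L:5}
We have $w=O(\epsilon^2d)$ and
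\begin{equation}\label{Sig}
\Sigma=-P+3P^2-12P^3+\lambda^2D^2P+O\big(\epsilon^4+\epsilon^2r^{-1}\ee^{-d/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
The Dirichlet inverse of $1-\partial_s^2$ has kernel at most $C\min(d,d',1)\ee^{-|s-s'|}$. It thus maps $d\,r^{-2-n\delta}$ to a function bounded by $Cd\,r^{-n\delta}$. The $n$-th coefficient of $\varrho^{-2}P=r^{-2}P(1+w/r)^{-2}$ involves only $w_1,\dots,w_{n-1}$, and $\epsilon^2d/r\le C\epsilon$. By induction, $w=O(\epsilon^2d)$. Hence $\Sigma=O(\epsilon^2d\,r^{-2})$, which proves \eqref{Sig} for $d\le1$.

Now let $d\ge1$, and put $\mathsf e=\epsilon^4+\epsilon^2\ee^{-d/2}$. Here $P$, $w$ and $\Sigma$ are $O(\epsilon)$, and $P''=O(\epsilon^3)$ by \eqref{Lag}. By interpolation, $P'=O(\epsilon^2)$. Since $|r-1|\le C\ee^{-d}$,
\[
w-w''=P(1+w)^{-2}+O(\mathsf e),\qquad\Sigma=(1+w)^{-1}-1+O(\mathsf e).
\]
Thus $(1-\partial_s^2)(w-P)=O(\epsilon^2)$, and $w-P=O(\epsilon^2)$ at $d=1$. The maximum principle gives $w-P=O(\epsilon^2)$ for $d\geq1$. Therefore $P''=-\lambda^2D^2P+O(\epsilon^4)$.

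Let $w^*=P-2P^2+7P^3-\lambda^2D^2P$. Since $(w^*)''=P''+O(\epsilon^4)$, both $w^*-(w^*)''$ and $P(1+w^*)^{-2}$ equal $P-2P^2+7P^3+O(\epsilon^4)$. Hence
\[
(1-\partial_s^2)(w-w^*)=F\cdot(w-w^*)+O(\mathsf e),
\]
where $F=O(\epsilon)$ has no constant term. Also $w-w^*=O(\epsilon^2)$ at $d=1$. The maximum principle and induction on $n$ give $w-w^*=O(\mathsf e)$. Expanding $(1+w^*)^{-1}-1$ proves \eqref{Sig}.
\end{proof}

Set $p=P/\epsilon$ and $\theta=j\epsilon(s+\ell)\in(0,j\pi)$. The $p_n$ are uniformly bounded and vanish at both ends. By \eqref{lam}, \eqref{Lag} and \eqref{Sig},
\begin{equation}\label{p}
(\partial_\theta^2+D^2)p=D^2\big[3\epsilon p^2+\epsilon^2\big(j^2(D^2-1)p-12p^3\big)\big]+e,
\end{equation}
where $e=O(\epsilon^3+\epsilon r^{-1}\ee^{-d/2})$. Let $\alpha_n\sin n\theta$ be the orthogonal projection of $p_n$ on $\sin n\theta$, and set
\[
\mathcal A=\sum\alpha_nz^n,\qquad p^0=\sum\alpha_nz^n\sin n\theta .
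\]

\begin{lemma}\label{L:6}
Along a sequence $\ell\to\infty$, $\mathcal A$ converges to $\frac{8j}3\frac{cz}{1+c^2z^2}$ for some $c\ne0$, and $p_n-p_n^0\to0$ uniformly.
\end{lemma}

\begin{proof}
Let $\mathcal G_n$ be the Dirichlet inverse of $\partial_\theta^2+n^2$ on the orthogonal complement of $\sin n\theta$, extended by $0$. Its kernel is Lipschitz and vanishes on the boundary, so it is bounded by $C\epsilon\min(d,d')$. As $\mathrm d\theta=j\epsilon\,\mathrm ds$, we get
\[
|\mathcal G_ne_n|\le C\epsilon^3\min(1,d\,r^{-n\delta}),\qquad\int|e_n\sin n\theta|\ud\theta\le C\epsilon^3 .
\]
Hence $p-p^0=O(\epsilon^2d)$. By \eqref{norm}, $\max|\alpha_n|$ is bounded and bounded away from $0$. Inserting this bound in \eqref{p} again, we find that, uniformly in $\theta$,
\[
|p_n-p^0_n-\epsilon p^1_n|\le C\epsilon^2,\qquad p^1_n=3n^2\mathcal G_n\big((p^0)^2\big)_n .
\]

We now test the $n$-th coefficient of \eqref{p} against $\sin n\theta$. For all integers $k,l$,
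\begin{equation}\label{three}
\int_0^{j\pi}\sin k\theta\,\sin l\theta\,\sin(k+l)\theta\ud\theta=0 .
\end{equation}
So the term of order $\epsilon$ vanishes, and we are left with
\begin{equation}\label{solv}
\int_0^{j\pi}\big(6p^0p^1+j^2(D^2-1)p^0-12(p^0)^3\big)_n\sin n\theta\ud\theta=O(\epsilon).
\end{equation}

For a series $h(z)$ with no constant term, let $h_\pm=h(z\ee^{\pm\ii\theta})$. With $F=\mathcal A/(2\ii)$ and $G=D^{-1}F$, we have $p^0=F_+-F_-$. The series
\[
\tilde p=\tfrac34D^2(G_+-G_-)^2-\tfrac32\,\ii\theta\,D(F_+^2-F_-^2)
\]
vanishes at $\theta=0$ and $\theta=j\pi$. It solves $(\partial_\theta^2+D^2)\tilde p=3D^2(p^0)^2$, because
\[
(\partial_\theta^2+D^2)(\theta h_\pm)=\pm2\ii Dh_\pm,\qquad(\partial_\theta^2+D^2)(G_+G_-)=4F_+F_- .
\]
So $\tilde p_n-p^1_n$ is a multiple of $\sin n\theta$. By \eqref{three}, we may replace $p^1$ by $\tilde p$ in \eqref{solv}.

The series tested in \eqref{solv} is then odd in $\theta$. For such a series $H(\theta,z)$, the integrals in \eqref{solv} are, up to a constant factor, the coefficients of
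\[
\av H=\frac1{2j\pi}\int_{-j\pi}^{j\pi}H(\theta,z\ee^{-\ii\theta})\ud\theta .
\]
This average obeys the rules
\[
\av{h_+H}=h\av H,\qquad\av{\theta}=\av{h_-}=0,\qquad\av{\ii\theta h_-}=-\tfrac12D^{-1}h .
\]
They give $\av{p^0}=F$, $\av{(p^0)^3}=F^3$, and
\begin{align*}
\av{p^0D^2(G_+-G_-)^2}&=F\,D^2(G^2)=2F^3+2FG\,DF,\\
\av{\ii\theta\,p^0D(F_+^2-F_-^2)}&=\tfrac12F^3+FG\,DF-\tfrac13F^3 .
\end{align*}
Hence $\av{p^0\tilde p}=\frac54F^3$, and \eqref{solv} becomes $j^2(D^2-1)F=\frac92F^3+O(\epsilon)$. Along a subsequence, $\mathcal A$ therefore converges to a nonzero solution of
\[
j^2(D^2-1)\mathcal A=-\tfrac98\mathcal A^3 .
\]
This equation determines all the coefficients from the first one, and $\frac{8j}3\frac{cz}{1+c^2z^2}$ solves it for every $c$.
\end{proof}

\subsection{End of the proof of Proposition \ref{P:FGR}}
We work along the sequence of Lemma \ref{L:6} and rescale $z$ so that $c=1$. Consider the left edge, where $d=s+\ell$ stays in a compact subset of $(0,\infty)$.

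By \eqref{p}, $\partial_\theta^2p_n$ is bounded on $\{d\ge d_0\}$ for any $d_0>0$. By interpolation, $\partial_\theta(p_n-p_n^0)\to0$ uniformly there. Thus $\partial_\theta p_n-n\alpha_n\to0$ at the edge. Since $P'=j\epsilon^2\partial_\theta p$, \eqref{Lag} gives $Y_n-\alpha_n/(2jn)\to0$, that is,
\[
Y-Y_0\to\Xi(z)=\tfrac43\arctan z .
\]
At the edge, $w$, $w'$ and $w''$ are $O(\epsilon^2)$ by Lemma \ref{L:5} and \eqref{Lag}. In \eqref{Bern} we have $\vartheta_y=O(\epsilon)$, and $1-\varrho'^2-2\varrho\varrho''-g(\varrho)$ vanishes for $\varrho=r$. So $\nu D\vartheta=O(\epsilon^2)$, and $\vartheta\to0$.

Move the origin of $y$ to $-\ell/2$. Then $Q\le\ee^y$ and $Q\to Q_\infty=(1+\ee^{-2y})^{-1/2}$. We have shown that $U(y+Y-Y_0,z)$ and $V(y+Y-Y_0,z)$ tend to $Q_\infty(y)$, locally uniformly in $y=Y_0(s)$. The $n$-th coefficient of the first series is $U_n$ plus a polynomial in the $Y_k$ and the derivatives of $U_0,\dots,U_{n-1}$, and similarly for $V$. By \eqref{UV}, locally uniform convergence of the coefficients implies that of their derivatives. Induction on $n$ thus gives
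\begin{equation}\label{lim}
U,\ V\to Q_\infty(y-\Xi(z))\quad\text{locally uniformly in }y .
\end{equation}

Next, $|U_n|+|V_n|\le C\ee^{(1-n\delta)y}$ for $y\le0$, uniformly in $\ell$. Indeed, assume this at lower orders. Then $-U_n''+(1-n\nu)U_n$ and $-V_n''+(1+n\nu)V_n$ are bounded by
\[
C\ee^{2y}(|U_n|+|V_n|)+C\ee^{(3-n\delta)y}.
\]
Since $1-n\nu-(1-n\delta)^2\ge\delta/2$, the claim follows from \eqref{lim} and the maximum principle on $(-\infty,-y_0]$, with $y_0$ large and fixed.

Consequently $|U_N''-\kappa^2U_N|\le C\ee^{2y}$ for $y\le0$, where $\kappa=\sqrt{1-N\nu}<1$. By \eqref{bad}, $U_N$ has no component along $\ee^{\pm\kappa y}$ at $-\infty$. Variation of constants then gives $|U_N|\le C\ee^{2y}$, uniformly in $\ell$. On the other hand, the limit of $U_N$ in \eqref{lim} is $c_N\ee^y+O(\ee^{3y})$, where
\[
\sum_{n\ge0}c_nz^n=\exp\big(-\tfrac43\arctan z\big).
\]
So $c_N=0$. But this function $h$ solves $(1+z^2)h'=-\frac43h$. Hence the numbers $b_n=3^nn!\,c_n$ satisfy
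\[
b_0=1,\qquad b_1=-4,\qquad b_{n+1}=-4b_n-9n(n-1)b_{n-1}.
\]
They are integers with $b_n\equiv(-1)^n\pmod 3$, so $c_N\ne0$. This contradiction proves Proposition \ref{P:FGR}. \qed

\section{Asymptotic stability}\label{S:AS}

\subsection{Regular frequencies}
Let $\nu_1,\dots,\nu_J$, $J\ge0$, be the internal modes at $\omega_0$. Let $N_j$ be the least integer with $N_j\nu_j>1$. We call $\omega_0$ \emph{regular} if:
\begin{itemize}
\item[(a)] there is no resonance;
\item[(b)] $1,\nu_1,\dots,\nu_J$ are linearly independent over $\mathbb Q$;
\item[(c)] for each $j$, the equation $(\cH-N_j\nu_j)\bU=G_{N_j}$ has no $L^2$ solution.
\end{itemize}
By Lemma \ref{L:2}, every $\omega_0\le\frac9{49}$ is regular. By Theorem \ref{T:2}, the observation following its proof, and Proposition \ref{P:FGR}, only countably many frequencies are not regular. We fix a regular $\omega_0$, on which constants may now depend. If $J=0$, all terms involving $z$ and $\bh_m$ below are absent.

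We return to the variable $x$. Let $\cH_\omega$ be the linearized operator at $\phi_\omega$, which is conjugate to $\omega\cH$. For $\omega$ near $\omega_0$, it has eigenvalues $\mu_j(\omega)=\omega\nu_j$ with real eigenfunctions $\bU_j=(U_j,V_j)$, smooth in $\omega$. Write $\cH_0=\cH_{\omega_0}$ and $\mu^0=(\mu_j(\omega_0))_j$.

At $\omega_0$, let $E$ be the complex span of the $\bU_j$, the $\sigma_1\bU_j$, and
\[
(\phi,-\phi),\quad(x\phi,-x\phi),\quad(\phi',\phi'),\quad(\partial_\omega\phi,\partial_\omega\phi).
\]
It is invariant under $\cH_0$ and contains all eigenfunctions with real eigenvalue. The form $\int\sigma_3\bU\cdot\tilde\bU$ is nondegenerate on $E$, by Lemma \ref{L:1} and $\partial_\omega\cM(\phi_\omega)>0$. Let $\Pi$ be the projection on $E$ that is orthogonal for this form. It commutes with $\cH_0$, with $\sigma_1$, with conjugation and with $x\mapsto-x$.

Let $K=\max N_j$ and
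\[
\mathbb M=\{m\in\Z^J:|m|_1\le K\}\setminus\{0,\pm e_1,\dots,\pm e_J\}.
\]
By (b), the numbers $m\cdot\mu^0$, $m\in\mathbb M$, are distinct. They are not eigenvalues and differ from $\pm\omega_0$. Fix $\eta>0$ such that $9\eta^2<\omega_0-|m\cdot\mu^0|$ whenever $|m|_1\le K$ and the right side is positive. Set $\rho=\ee^{-\eta\langle x\rangle/4}$.

For $m\in\mathbb M$, the operator $\cH_0-m\cdot\mu^0:X_\eta\to X_\eta^0$ is injective and Fredholm, and its range contains $E$. Choose a complement of this range spanned by real test functions, each even or odd, and apply $1-\Pi$ to it. We obtain a finite-dimensional complement $Z_m\subset\ker\Pi$, whose elements are $O(\ee^{-2\eta|x|})$. We take $Z_{-m}=\sigma_1Z_m$. Note that $Z_m=\{0\}$ if $|m\cdot\mu^0|<\omega_0$.

\subsection{Refined profile}

\begin{lemma}\label{L:7}
There are polynomials in $(z,\bar z)$, $z\in\mathbb C^J$, depending smoothly on $\omega$ near $\omega_0$,
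\begin{gather*}
\Phi=\phi_\omega+\sum_j(z_jU_j+\bar z_jV_j)+O(|z|^2)\in X_\eta,\\
\tilde\mu_j=\mu_j+O(|z|^2)\in\R,\qquad \bh_m=O(|z|^2)\in Z_m\quad(m\in\mathbb M),
\end{gather*}
with the following properties. Under $z_j\mapsto\ee^{\ii\theta_j}z_j$, the $\tilde\mu_j$ are invariant and $\bh_m$ is multiplied by $\ee^{\ii m\cdot\theta}$. The error
\[
\mathcal R=\sum_j\tilde\mu_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})\Phi+\Phi''-\omega\Phi+f(\Phi)
\]
satisfies $(\mathcal R,-\bar{\mathcal R})=\sum\bh_m+O(|z|^{K+1})$ in $X_\eta^0$. Finally, for small $z$,
\begin{equation}\label{low}
|z|^K+|\cP(\Phi)|\le C\sh,\qquad\text{where }\ \sh=\sum_m\|\bh_m\| .
\end{equation}
\end{lemma}

\begin{proof}
We look for
\[
\Phi=\sum_{|p|+|q|\le K}z^p\bar z^q\Phi_{pq},\qquad\tilde\mu_j=\mu_j+\sum_{q\ne0}\mu_{j,q}z^q\bar z^q,
\]
with real coefficients. We give $z_j$ and $\bar z_j$ the parity of $\bU_j$, and require $\Phi_{pq}$ to have the parity of $z^p\bar z^q$. With $m=p-q$, the coefficient of $z^p\bar z^q$ in $(\mathcal R,-\bar{\mathcal R})$ is
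\[
\bh_{pq}=G_{pq}-(\cH_\omega-m\cdot\mu)(\Phi_{pq},\Phi_{qp}).
\]
Here $G_{pq}=-\sigma_1G_{qp}$ is real and has the parity of $z^p\bar z^q$. It is determined by the terms of lower degree, except for a term $\mu_{j,q}\bU_j$ when $m=e_j$, and the symmetric term when $m=-e_j$. We proceed by induction on $|p|+|q|\ge2$, treating $(p,q)$ and $(q,p)$ together.

If $m=0$, the equation $\bh_{pp}=0$ amounts to inverting $L_+$ on even functions, which is possible. If $m=e_j$, we choose $\mu_{j,q}$ so that $\int\sigma_3G_{pq}\cdot\bU_j=0$, and we solve $\bh_{pq}=0$ with $\int\sigma_3(\Phi_{pq},\Phi_{qp})\cdot\bU_j=0$. If $m\in\mathbb M$, we use that
\[
(\bU,\bh)\mapsto(\cH_\omega-m\cdot\mu)\bU+\bh
\]
is an isomorphism from $X_\eta\times Z_m$ to $X^0_\eta$ at $\omega_0$, hence also near $\omega_0$. This determines $\Phi_{pq}$, $\Phi_{qp}$ and $\bh_{pq}\in Z_m$. We set $\bh_m=\sum_{p-q=m}z^p\bar z^q\bh_{pq}$.

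For $q=0$ and $p=ne_j$ with $n\le N_j$, this recursion is \eqref{Gn} up to scaling. By (c), $\bh_{N_je_j,0}\ne0$ at $\omega_0$. Since
\[
\bh_{N_je_j}=z_j^{N_j}\big(\bh_{N_je_j,0}+O(|z|^2)\big),
\]
we get $|z|^K\le C\sh$. In particular $\|\mathcal R\|\le C\sh$.

Decompose the polynomial $\cP(\Phi)$ into harmonics $\cP_m$, $|m|_1\le2K$, on the torus $\{(\ee^{\ii\theta_j}z_j)_j\}$. Both $\sh$ and $\tilde\mu$ are constant on this torus. Since $\Phi(\bar z)=\overline{\Phi(z)}$, the mean $\cP_0$ vanishes. Along the flow $\dot z_j=-\ii\tilde\mu_jz_j$, the derivative of $\cP(\Phi)$ is $-\ii\sum(m\cdot\tilde\mu)\cP_m$. Its modulus also equals $2|\operatorname{Re}\int\mathcal R\,\bar\Phi'|\le C\sh$. Taking Fourier coefficients on the torus and using (b), we obtain $|\cP_m|\le C\sh$.
\end{proof}

\subsection{Modulation}
Let $\varepsilon>0$ be small and let $\psi(0)$ be close enough to $\phi_{\omega_0}$. By Proposition \ref{P:orb} and the implicit function theorem, there are $C^1$ functions $\gamma,\sigma,\beta,\omega,z$ of $t\ge0$ such that
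\begin{gather*}
\psi(t,x+\sigma)=\ee^{\ii\gamma}(\Psi+u),\qquad\Psi=\ee^{\ii\beta x}\Phi(\omega,z),\qquad\Pi\bu=0\ \text{ for }\ \bu=(u,\bar u),\\
\|u\|_{H^1}+|\beta|+|\omega-\omega_0|+|z|\le\varepsilon .
\end{gather*}
The function $u$ solves
\begin{equation}\label{u}
\ii u_t+u_{xx}-\dot\gamma u-\ii\dot\sigma u_x+f(\Psi+u)-f(\Psi)=-\mathcal S,
\end{equation}
where
\begin{multline*}
\ee^{-\ii\beta x}\mathcal S=\mathcal R-\dot\beta x\Phi+\ii\dot\omega\partial_\omega\Phi-\ii(\dot\sigma-2\beta)\Phi'\\
-(\dot\gamma-\omega+\beta^2-\beta\dot\sigma)\Phi+\ii\,\mathrm d_z\Phi[\dot z+\ii\tilde\mu z].
\end{multline*}
Here $\tilde\mu z=(\tilde\mu_jz_j)_j$. Set
\[
\sa=(\dot\beta,\ \dot\omega,\ \dot\sigma-2\beta,\ \dot\gamma-\omega+\beta^2-\beta\dot\sigma,\ \dot z+\ii\tilde\mu z),\qquad\cD=\|\rho u\|+\sh .
\]
By Lemma \ref{L:7}, and since $|z|^{K+1}\le C\varepsilon\sh$, \eqref{u} can be written
\begin{equation}\label{bu}
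\ii\bu_t-\cH_0\bu+\sum\bh_m=\bF-\mathbf e .
\end{equation}
Here $\mathbf e\in E$ is an injective linear function of $\sa$, and $\bF=\ii\dot\sigma\bu_x+\bF'+\bF''$ with
\[
|\dot\sigma|\le C(\varepsilon+|\sa|),\qquad|\bF'|\le C(\varepsilon+|\sa|)|u|,\qquad\|\rho^{-1}\bF''\|\le C\varepsilon(|\sa|+\sh).
\]
Applying $\Pi$ gives $\mathbf e=\Pi\bF$. After an integration by parts in the term $\bu_x$, we deduce
\begin{equation}\label{mod}
|\sa|\le C\varepsilon\cD .
\end{equation}

We will also use \eqref{u} in the form
\begin{equation}\label{u2}
\ii u_t+u_{xx}-\dot\gamma u-\ii\dot\sigma u_x+f(u)=-\mathcal T,\qquad\|\langle x\rangle\rho^{-1}\mathcal T\|\le C\cD .
\end{equation}
The bound follows from \eqref{mod} and $|f(\Psi+u)-f(\Psi)-f(u)|\le C|\Psi||u|$.

\subsection{Virial estimate}
The virial identity has to be written in the frame of the soliton. For this purpose we define
\[
\tilde\beta=\frac{\cP(\psi)-\cP(u)}{\cM(\psi)-\cM(u)} .
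\]
The denominator is $\cM(\Phi)+O(\|\rho u\|)$. The numerator is $\beta\cM(\Phi)+\cP(\Phi)+O(\|\rho u\|)$. So \eqref{low} and \eqref{mod} give
\begin{equation}\label{beta}
|\tilde\beta-\beta|+|\dot\sigma-2\tilde\beta|\le C\cD .
\end{equation}

Let $A$ be large, and let $\varepsilon$ be small depending on $A$. Constants $C$ and $c$ are independent of $A$, $\varepsilon$ and $T$, while $C_A$ may depend on $A$. Set
\[
\zeta=\ee^{-\langle x\rangle/A},\qquad\tilde u=\ee^{-\ii\tilde\beta x}u,\qquad w=\zeta\tilde u,\qquad\cY^2=\|w_x\|^2+\cD^2 .
\]
Integrating $w_x$ from a point of $[0,1]$, and using $|\tilde\beta|\le1/A$, we find
\begin{equation}\label{Y}
|w|\le C\langle x\rangle^{1/2}\cY,\qquad A^{-1}\|\zeta^2u\|+\|\zeta^2u_x\|\le C\cY .
\end{equation}
In particular $\|\rho u_x\|\le C\cY$. By \eqref{u2} and the conservation laws,
\begin{equation}\label{MP}
\Big|\frac{\mathrm d}{\mathrm dt}\cM(u)\Big|+\Big|\frac{\mathrm d}{\mathrm dt}\cP(u)\Big|+\Big|\frac{\mathrm d\tilde\beta}{\mathrm dt}\Big|\le C\int|\mathcal T|(|u|+|u_x|)\le C\cY^2 .
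\end{equation}
As usual, this computation and the next one are justified for $H^1$ solutions by regularization.

\begin{proposition}\label{P:vir}
For all $T>0$, $\ \|\cY\|_{L^2(0,T)}\le C_A\varepsilon+C\|\cD\|_{L^2(0,T)}$.
\end{proposition}

\begin{proof}
Let $\varphi=\int_0^x\zeta^2$, so that $|\varphi|\le\min(|x|,A)$, and let
\[
\mathcal I=\operatorname{Im}\int\varphi\,\bar{\tilde u}\,\tilde u_x=\operatorname{Im}\int\varphi\,\bar u\,u_x-\tilde\beta\int\varphi|u|^2 .
\]
From \eqref{u2},
\begin{multline*}
\dot{\mathcal I}=2\|w_x\|^2+\int(\ln\zeta)''|w|^2-\int\zeta^2\big(\tfrac12|u|^4-\tfrac23|u|^6\big)\\
-(\dot\sigma-2\tilde\beta)\operatorname{Im}\int\bar ww_x-\frac{\mathrm d\tilde\beta}{\mathrm dt}\int\varphi|u|^2
+O\Big(\int\langle x\rangle|\mathcal T|(|u|+|u_x|)\Big).
\end{multline*}
Since $(\ln\zeta)''=-A^{-1}\langle x\rangle^{-3}$, the second term is $O(A^{-1}\cY^2)$ by \eqref{Y}. For the third one, we argue as in \cite[Claim 1]{KMM}. An integration by parts on each half-line gives
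\[
\int\ee^{2|x|/A}|w|^4\le2A\int\ee^{2|x|/A}|w|^3|w_x|\le CA\varepsilon\Big(\int\ee^{2|x|/A}|w|^4\Big)^{1/2}\|w_x\| .
\]
Hence $\int\zeta^2|u|^4\le CA^2\varepsilon^2\|w_x\|^2$. By \eqref{beta}, \eqref{MP} and \eqref{u2}, the last three terms are bounded by $C\varepsilon\cY^2$, $CA\varepsilon^2\cY^2$ and $C\cD\cY$. Thus $\dot{\mathcal I}\ge\|w_x\|^2-C\cD^2$. We integrate and use $|\mathcal I|\le CA\varepsilon^2$.
\end{proof}

\subsection{Smoothing estimate}
The next lemma controls the radiation and the internal modes together. Its constant does not depend on the support of $\bv$.

\begin{lemma}\label{L:8}
For all $\tau\in\R$, all $\bh_m\in Z_m$, and all compactly supported $\bv\in H^1(\R;\mathbb C^2)$ with $(\cH_0-\tau)\bv\in L^1$,
\begin{multline*}
\|\rho\bv\|+\sum\|\bh_m\|\\
\le C\Big(\big\|(\cH_0-\tau)\bv-\sum\bh_m\big\|_{L^1}+\|\Pi\bv\|+\sum|\tau-m\cdot\mu^0|\,\|\bh_m\|\Big).
\end{multline*}
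\end{lemma}

\begin{proof}
Otherwise, there is a sequence along which the left side equals $1$ and the bracket tends to $0$. Each component $v$ of $\bv$ solves $-v''+\kappa^2v=F$, with $\kappa^2=\omega_0\mp\tau$ and $F$ bounded in $L^1$. Since $v$ has compact support, every square root $\kappa$ with $\operatorname{Re}\kappa\ge0$ satisfies
\begin{equation}\label{ode}
|v'+\kappa v|(x)\le\int_x^\infty|F|,\qquad|v'-\kappa v|(x)\le\int_{-\infty}^x|F| .
\end{equation}
So $|v'|+|\kappa v|\le C$. If $|\tau|\to\infty$, then $\bv\to0$ uniformly and $\bh_m\to0$, which is impossible. We may thus assume that $\tau$ and the $\bh_m$ converge, and that $\bv$ converges locally uniformly, with $|\bv|\le C\langle x\rangle$. Then $F$ converges in $L^1$.

The limits, denoted by the same letters, satisfy
\[
(\cH_0-\tau)\bv=\sum\bh_m,\qquad\Pi\bv=0,\qquad(\tau-m\cdot\mu^0)\bh_m=0,
\]
and they are not all zero. Moreover, \eqref{ode} holds with $F=O(\ee^{-2\eta|x|})$, and for both roots if $\kappa^2<0$. Therefore $v$ decays exponentially if $\kappa\ne0$, and is bounded if $\kappa=0$.

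If some $\bh_m\ne0$, then $\tau=m\cdot\mu^0$ and the other $\bh_{m'}$ vanish. By the choice of $\eta$, $\bv\in X_\eta$. This contradicts the definition of $Z_m$. So all $\bh_m$ vanish, and $\bv$ is an eigenfunction, since there is no resonance by (a). Hence $\bv\in E\cap\ker\Pi=\{0\}$, a contradiction.
\end{proof}

\begin{proposition}\label{P:smo}
For all $T>3$,
\[
\|\cD\|_{L^2(0,T)}\le C_A\varepsilon+(CA^{-1/2}+C_A\varepsilon)\|\cY\|_{L^2(0,T)} .
\]
\end{proposition}

\begin{proof}
Let $\chi(x)=\chi_1(x/A)$, where $\chi_1$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\vartheta(t)$ be smooth, supported in $[0,T]$ and equal to $1$ on $[1,T-1]$, with $|\vartheta|+|\dot\vartheta|\le C$. By \eqref{bu}, $\bv=\vartheta\chi\bu$ solves
\[
\ii\bv_t-\cH_0\bv+\sum\vartheta\bh_m=\bF_1,
\]
where
\[
\bF_1=\ii\dot\vartheta\chi\bu+\vartheta\Big[\sigma_3(2\chi'\bu_x+\chi''\bu)+(1-\chi)\sum\bh_m+\chi(\bF-\mathbf e)\Big].
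\]
Let $\mathcal B$ denote the right side of the proposition. By the Cauchy--Schwarz inequality on $[-2A,2A]$ and \eqref{Y},
\[
\|\chi'u_x\|_{L^1_xL^2_t}+\|\chi''u\|_{L^1_xL^2_t}\le CA^{-1/2}\|\cY\|_{L^2(0,T)} .
\]
In the same norm, the first term of $\bF_1$ is at most $C_A\varepsilon$. The last two are at most $C\ee^{-cA}\|\cY\|_{L^2}$ and, by \eqref{mod} and \eqref{Y}, $C_A\varepsilon\|\cY\|_{L^2}$. So $\|\bF_1\|_{L^1_xL^2_t}\le C\mathcal B$.

Next, $\Pi\bv=-\vartheta\,\Pi(1-\chi)\bu$, and \eqref{Y} gives
\[
\|\Pi\bv\|+\|\rho(1-\chi)u\|\le C\ee^{-cA}\cY .
\]
Finally, by the equivariance in Lemma \ref{L:7} and by \eqref{mod},
\[
\|(\ii\partial_t-m\cdot\mu^0)\bh_m\|\le C(\varepsilon\sh+|\sa|)\le C\varepsilon\cD .
\]
Hence $(\ii\partial_t-m\cdot\mu^0)(\vartheta\bh_m)$ is bounded by $C\mathcal B$ in $L^2_{t,x}$.

We take the Fourier transform in $t$, so that $\ii\partial_t$ becomes $\tau$, and apply Lemma \ref{L:8} for almost every $\tau$. By Minkowski's inequality and Plancherel's theorem,
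\[
\|\widehat\bF_1\|_{L^2_\tau L^1_x}\le C\|\bF_1\|_{L^1_xL^2_t}.
\]
We conclude that $\|\vartheta\cD\|_{L^2}\le C\mathcal B$. On the two remaining unit intervals, $\cD\le C\varepsilon$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:1}}
We fix $A$ large and then $\varepsilon$ small. Propositions \ref{P:vir} and \ref{P:smo} give $\|\cY\|_{L^2(0,T)}\le C_A\varepsilon$ for all $T$. By \eqref{low},
\[
\int_0^\infty\big(\cY^2+\|\rho u\|^2+|z|^{2K}\big)\ud t<\infty .
\]
The functions $\|\rho u\|^2$ and $|z|^{2K}$ have bounded derivatives, by \eqref{u2} and \eqref{mod}. So they tend to $0$, and so does $\cD$. Since $\|\rho u\|_{L^\infty}^2\le C\|u\|_{H^1}\|\rho u\|$, we see that $u\to0$ locally uniformly.

By \eqref{MP}, $\tilde\beta$ and $\cM(u)$ have limits. By \eqref{beta}, $\beta$ has a limit $\beta_+$. Moreover, $\cM(\phi_{\omega(t)})=\cM(\psi)-\cM(u)+o(1)$ converges, so $\omega$ has a limit $\omega_+$. Thus $\Psi\to\ee^{\ii\beta_+x}\phi_{\omega_+}$ locally uniformly. This proves the conclusion of the theorem at every regular frequency.

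Let $\Omega_*$ be the set of $\omega_0$ at which this conclusion fails for every $\delta>0$. It contains no regular frequency, so it is a countable subset of $(\frac9{49},\frac3{16})$. Its complement is open, because $\omega\mapsto\phi_\omega$ is continuous in $H^1(\R)$. \qed

\begin{thebibliography}{99}

\bibitem{AAA} M. O. D. Alotaibi, L. Al Sakkaf and U. Al Khawaja, \emph{Flat-top solitons as acoustic resonant cavities}, arXiv:2611.10964.

\bibitem{BP} V. S. Buslaev and G. S. Perelman, \emph{On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2, 164 (1995), 75--98.

\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007), 1070--1111.

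\bibitem{CG} C. Collot and P. Germain, \emph{Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations}, arXiv:2306.03668.

\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, preprint, 2025.

\bibitem{CM1} S. Cuccagna and M. Maeda, \emph{Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method}, arXiv:2111.02681.

\bibitem{CM2} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, arXiv:2404.14287.

\bibitem{CM3} S. Cuccagna and M. Maeda, \emph{On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule}, arXiv:2405.11763.

\bibitem{Kim} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

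\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022), 2133--2167.

\bibitem{M1} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. 3 (2022), 839--867; arXiv:2110.01492.

\bibitem{M2} Y. Martel, \emph{Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation}, Invent. Math. 237 (2024); arXiv:2312.11016.

\bibitem{Oh} M. Ohta, \emph{Stability and instability of standing waves for one dimensional nonlinear Schr\"odinger equations with double power nonlinearity}, Kodai Math. J. 18 (1995), 68--74.

\bibitem{PKA} D. E. Pelinovsky, Y. S. Kivshar and V. V. Afanasjev, \emph{Internal modes of envelope solitons}, Physica D 116 (1998), 121--142.

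\bibitem{R1} G. Rialland, \emph{Asymptotic stability of solitary waves for the 1D near-cubic non-linear Schr\"odinger equation in the absence of internal modes}, arXiv:2310.01019.

\bibitem{R2} G. Rialland, \emph{Asymptotic stability of solitons for near-cubic NLS equation with an internal mode}, arXiv:2404.13980.

\bibitem{SM} B. R. Seymour and M. P. Mortell, \emph{Nonlinear resonant oscillations in open tubes}, J. Fluid Mech. 60 (1973), 733--749.

\bibitem{Si} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations. I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{TAMP} M. Tylutki, G. E. Astrakharchik, B. A. Malomed and D. S. Petrov, \emph{Collective excitations of a one-dimensional quantum droplet}, Phys. Rev. A 101 (2020), 051601.

\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.

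\end{thebibliography}

\end{document}
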